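# Small-Time Global Controllability of the Multidimensional Viscous Burgers System under a Convex Hull Condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the viscous Burgers system in dimension $d\ge2$, actuated in an open set $\omega$, we give a geometric condition for global controllability in arbitrarily small time. The condition is that the domain be filled by repeatedly joining points of $\omega$ by segments. Under this condition, we prove: 1- Approximate controllability, in the max norm, between any two states. 2- Exact controllability to trajectories from any initial state. In a convex domain, each of these properties holds if and only if the convex hull of $\omega$ is the whole domain, and the same criterion governs boundary actuation. On a flat torus, every nonempty $\omega$ suffices. These results have no counterpart in dimension one. The proof uses thin, fast jets flowing in opposite directions, which carry a prescribed increment out of $\omega$ and are then erased by diffusion.

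## 1 Introduction

The viscous Burgers system is the Navier–Stokes system without pressure and incompressibility. It was introduced as a model of turbulence, and its multidimensional version also appears in cosmology and in interface growth; see [2]. In control theory, it is a standard test of whether convection can be used to steer large states.

In dimension one, the answer is mostly negative. The equation is locally controllable to trajectories, but it is not approximately controllable by a localized input [6, 9], even in large time [22]. Small-time global null controllability fails with an interior control [8], and also when both ends of the interval are actuated [13]. Trajectories can be reached if the time is large [22], while the known small-time global results use an additional force acting on the whole interval [3, 20].

Much less is known in higher dimensions. The closest work is due to Imanuvilov and Puel [15], who studied a *scalar* two-dimensional Burgers equation. They obtained global null controllability from the boundary when the uncontrolled part lies in a line parallel to the convection, and a negative result in another geometry. For the Navier–Stokes equations, small-time global controllability is known on the torus [11] and with slip walls [5], and recent preprints establish it with no-slip walls [14, 17]. Those proofs rely on the pressure, through which a localized force acts at a distance. For the Burgers system with $d\geq 2$, we know of no result on small-time global approximate controllability, or controllability to arbitrary trajectories, by localized or boundary inputs. The difficulty is that a fast flow is easy to launch from $\omega$, but nothing stops it afterwards.

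In this paper, we settle both questions in convex domains and on tori, and we give a sufficient condition in general domains. We launch thin jets along a segment whose two ends lie in $\omega$. Each jet consists of layers moving in opposite directions, so it cancels itself by transverse diffusion. The jets deposit a prescribed velocity near the segment and leave the rest of the state almost unchanged. A neighborhood of the segment can then serve as a new control region.

Several ingredients have precedents. The overall scheme is Coron's return method [4], and shear solutions were used for the scalar equation in [15]. Flushing by a viscous front appears in [12, 20]. Vanishing moments are used to speed up dissipation in [5]. The successive enlargement of the set of inputs is in the spirit of Agrachev and Sarychev [1]. Our obstruction adapts the one-dimensional bounds of [6, 9], and the final local step is a time iteration as in [19, 21].

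Section 2 formulates the problem, Section 3 states the results, and Section 4 proves the main theorem. The lemmas are proved in the Appendix.

*Notation.* We write $u(t)$ for $u(\cdot,t)$, $|\cdot|_\infty$ for the max norm, and $\operatorname{conv}$ for the convex hull. The space $X$ consists of the continuous maps $\bar\Omega\to\mathbb R^d$ vanishing on $\partial\Omega$. The subscript in $\mathcal C_c$ means compact support. We write $u\in W^{2,1}_p$ if $u,u_t,\nabla u,\nabla^2u\in L^p$. On a torus, a segment is an injective image of a straight segment. A solution is *free* if the control is zero.

## 2 Problem formulation

### 2.1 Class of systems

Consider the system

$$
\Sigma:\ \begin{cases}
u_t+(u\cdot\nabla)u=\nu\Delta u+f_o+f & \text{in }\Omega\times(0,T),\\
u=0 & \text{on }\partial\Omega\times(0,T),\\
u(0)=u_o\in X,
\end{cases}
$$

where $u(x,t)\in\mathbb R^d$ is the state, $\nu>0$, $f_o$ is a given force, and $f$ is the control.

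**Assumption 1.** *We have $d\ge2$. The set $\Omega$ is either a bounded connected open subset of $\mathbb R^d$ with smooth boundary, or a flat torus. The set $\omega\subset\Omega$ is open and nonempty, and $f_o\in L^\infty(\Omega\times(0,+\infty))$.*

**Definition 1.** *A control is a map $f\in L^\infty(\Omega\times(0,T))$ vanishing for $x\notin\omega$. A solution is a map $u\in\mathcal C([0,T];X)$ that verifies $\Sigma$, has $t^{1/2}|\nabla u(t)|_\infty$ bounded, and belongs to $W^{2,1}_p(\Omega\times(t,T))$ for all $t>0$ and $p<\infty$.*

Each $u_o$ and each control generate a unique solution; see Lemma 9.

### 2.2 Control objective

We look for the sets $\omega$ for which the following two properties hold.

**Property 1 (Approximate controllability).** *For all $T,\varepsilon>0$ and $u_o,u_1\in X$, there is a control such that $|u(T)-u_1|_\infty\le\varepsilon$.*

**Property 2 (Exact controllability to trajectories).** *For all $T>0$, all $u_o\in X$, and every free solution $\hat u$, there is a control such that $u(T)=\hat u(T)$.*

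We will see that both are ruled out by the next one.

**Property 3 (One-sided bound).** *There exist $x_*\in\Omega$ and a unit vector $e$ such that, for every $u_o$ and every control,*

$$
u(x,t)\cdot e\ge-\frac{2\nu}{(x-x_*)\cdot e}-|u_o|_\infty-t|f_o|_\infty\quad\text{whenever }(x-x_*)\cdot e>0. \tag{1}
$$

**Remark 1.** For $f_o=0$, Property 2 contains small-time global null controllability.

## 3 Main results

Let $\omega_0:=\omega$, and let $\omega_{i+1}$ be the union of all segments contained in $\Omega$ whose endpoints lie in $\omega_i$. These sets are open and increasing. We call

$$
\operatorname{hull}(\omega):=\bigcup_{i\ge0}\omega_i
$$

the hull of $\omega$ in $\Omega$.

**Theorem 1.** *Let Assumption 1 hold.*

- *If $\operatorname{hull}(\omega)=\Omega$, then Properties 1 and 2 hold.*
- *If $\Omega\subset\mathbb R^d$ is not contained in $\operatorname{conv}\omega$, then Property 3 holds. In this case, approximate controllability fails for every $T$, and exact controllability to trajectories fails for all small $T$.*

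*In particular, if $\Omega$ is convex, each of Properties 1 and 2 is equivalent to $\operatorname{conv}\omega=\Omega$. If $\Omega$ is a torus, both hold for every $\omega$.*

The last two statements follow from the bullets. Indeed, $\operatorname{hull}(\omega)=\operatorname{conv}\omega$ in a convex domain. On a torus, a line whose direction has rationally independent lattice coordinates is injective and dense in both directions, so $\omega_1=\Omega$.

**Remark 2.** The restriction $d\ge2$ is essential. A neighborhood of the two ends of an interval has full hull, and yet Property 2 fails [13].

**Remark 3.** The condition does not depend on $\nu$, $T$, $f_o$, or the size of the states, and it allows uncontrolled walls. For instance, if $\Omega$ is a ball with a convex hole, an arbitrarily thin layer along the outer sphere suffices.

**Remark 4.** If all the data are parallel to a fixed vector $e$, the approximations and controls in the proofs of Proposition 2 and Lemma 7 below can be chosen parallel to $e$. Hence the scalar equation $v_t+v\,\partial_ev=\nu\Delta v+f_o+f$, which is the type considered in [15], has Properties 1 and 2 if each point lies on a segment in $\Omega$ parallel to $e$ with both ends in $\omega$.

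### 3.1 Further results: Boundary actuation

Let $\Omega$ be convex, let $\Gamma\subset\partial\Omega$ be relatively open, and let $X_\Gamma$ be the space of continuous fields on $\bar\Omega$ vanishing on $\partial\Omega\setminus\Gamma$. We set $f=0$ and take the trace on $\Gamma$ as the input. A controlled solution is then any $u\in\mathcal C([0,T];X_\Gamma)$ that is locally $W^{2,1}_p$ for all $p<\infty$ and solves the equation in $\Omega$.

**Proposition 1.** *For this system, with $u_o,u_1\in X_\Gamma$ and $\hat u$ a free solution to $\Sigma$, each of Properties 1 and 2 is equivalent to $\Omega\subset\operatorname{conv}\Gamma$.*

*Proof.* If $\Omega\not\subset\operatorname{conv}\Gamma$, the argument of Section 4.3 applies with $\Gamma$ in place of $\omega$.

Suppose that $\Omega\subset\operatorname{conv}\Gamma$. Push $\partial\Omega$ along the outer normal by a smooth nonnegative amount that is positive exactly on $\Gamma$. This gives a smooth domain $\tilde\Omega$. Let $\omega:=\tilde\Omega\setminus\bar\Omega$.

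Given $x\in\Gamma$, some $x'\in\Gamma$ lies off the tangent hyperplane at $x$. The chord $[x,x']$ passes through $\Omega$ and is transversal to $\partial\Omega$ at both ends, so a slight prolongation of it has both ends in $\omega$. Thus the hull of $\omega$ in $\tilde\Omega$ contains $\Gamma$. Its intersection with $\Omega$ is an open convex set whose closure contains $\Gamma$, and therefore equals $\Omega$. The hull is thus $\tilde\Omega$.

Every field in $X_\Gamma$ extends, with the same max norm, to a continuous field vanishing on $\partial\tilde\Omega$. Property 1 follows from Theorem 1 in $\tilde\Omega$, by restriction. For Property 2, we first approach $\hat u(T/2)$ at time $T/2$. We then extend the difference to $\tilde\Omega$ and apply Lemma 7 there, with $\hat u$ extended by zero. ∎

## 4 Proof of Theorem 1

We treat the three properties in turn. In Sections 4.1 and 4.2, the scaling $u(x,t)=\nu\tilde u(x,\nu t)$ lets us assume that $\nu=1$. Given a solution $u$, we write

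$$
L:=\partial_t+u\cdot\nabla-\Delta .
$$

"Comparison" refers to Lemma 8.

### 4.1 Proof of Property 1 (Approximate controllability)

#### Reduction to one segment

Let $\mathcal A(\omega)$ be the set of increments $g\in X$ with the following property. For every initial time $t'$, every state $u(t')\in X$, and every $\varepsilon>0$, there exist $t''\in(t',t'+\varepsilon)$ and a control such that $|u(t'')-u(t')-g|_\infty<\varepsilon$.

**Lemma 1.** *The set $\mathcal A(\omega)$ is closed, is stable under addition, and contains $\mathcal C_c(\omega;\mathbb R^d)$. If $\omega'$ is open and $\mathcal C_c(\omega';\mathbb R^d)\subset\mathcal A(\omega)$, then $\mathcal A(\omega')\subset\mathcal A(\omega)$.*

Consider a segment $[x_0,x_0+\ell e]\subset\Omega$ with $|e|=1$ and both ends in $\omega$. Near it, we write $x=x_0+se+y$, where $y\in e^\perp\simeq\mathbb R^m$ and $m:=d-1\ge1$.

**Proposition 2.** *For $R>0$ small enough, $ge\in\mathcal A(\omega)$ for every scalar function $g\in\mathcal C_c(\{0<s<\ell,\ |y|<R\})$.*

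This proposition implies Property 1. A point of $\omega_1\setminus\omega$ is interior to a segment with ends in $\omega$. Small rotations about that point give $d$ such segments with independent directions. Hence every field supported close enough to the point belongs to $\mathcal A(\omega)$, and a partition of unity gives $\mathcal C_c(\omega_1;\mathbb R^d)\subset\mathcal A(\omega)$.

Applying this to $\omega_i$ and using Lemma 1, we obtain by induction

$$
\mathcal C_c(\omega_{i+1};\mathbb R^d)\subset\mathcal A(\omega_i)\subset\mathcal A(\omega).
$$

If $\operatorname{hull}(\omega)=\Omega$, it follows that $\mathcal A(\omega)=X$.

By comparison with a smooth approximation of $u_1$, there is $\theta\in(0,T)$ such that free solutions starting within $\varepsilon/4$ of $u_1$ stay within $\varepsilon$ of $u_1$ for a time $\theta$. We wait until $T-\theta$, steer to within $\varepsilon/4$ of $u_1$ before time $T$, and switch the control off.

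The rest of this subsection proves Proposition 2.

#### Tracking a reference

Choose $R<\ell/10$ such that the closed $4R$-neighborhood of the segment is embedded in $\Omega$, and the closed balls of radius $4R$ around its ends lie in $\omega$. Let $\Omega'$ be $\Omega$ with these two balls removed, and let

$$
Z:=\{x\in\Omega':0<s<\ell,\ |y|<3R\}.
$$

This tube is bounded by its lateral surface and by two spherical caps.

Fix a smooth cutoff $\Xi(y)\in[0,1]$, equal to $1$ for $|y|\le2R$ and supported in $|y|<3R$. Functions on $Z$ containing the factor $\Xi$ extend smoothly by zero to $\Omega'$. Fix also $\chi_o\in\mathcal C_c^\infty(\omega;[0,1])$ equal to $1$ near the two balls.

Let $\bar u$ be a smooth field on $\overline{\Omega'}\times[t',t'']$ vanishing on $\partial\Omega$. *Tracking $\bar u$* means replacing $u(t')$ by $\chi_o\bar u(t')+(1-\chi_o)u(t')$, and then solving

$$
Lu=f_o\ \text{ in }\Omega',\qquad u=\bar u\ \text{ on }\partial\Omega'. \tag{2}
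$$

The replacement multiplies $u-\bar u$ by $1-\chi_o$, so it preserves pointwise bounds on this error.

**Lemma 2.** *Let $u$ result from a free evolution of positive duration, followed by finitely many tracking steps. Then some solution to $\Sigma$ with the same initial state coincides with $u$ outside a compact subset of $\omega$.*

We decompose $u=ve+z$ with $z\perp e$, and similarly for every other field. The errors

$$
w:=v-\bar v,\qquad \zeta:=z-\bar z
$$

vanish on $\partial\Omega'$.

#### The jets

Fix $\varepsilon\in(0,1)$. We begin with a short free evolution that moves the state by at most $\varepsilon$, and we call the resulting state $u_o$. We then choose:

- a polynomial $G(s,y)$ in $s$, with coefficients in $\mathcal C_c(\{|y|<R\})$, such that $|G-g|\le\varepsilon$ for $0\le s\le\ell$;
- a field $u_\flat\in\mathcal C_c^\infty(\Omega)$ such that $|u_\flat-u_o|_\infty\le\varepsilon$;
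- a small $\mu\in(0,1)$ and a field $u_*\in\mathcal C_c^\infty(\Omega)$, polynomial on $\{0\le s\le\ell,\ |y|\le3R\}$, such that $|u_*-u_o|_\infty\le\mu^2$.

After these, we choose $\tau_a<1$ small and $\tau_b\ge1/\mu$ large, then $\delta\in(0,\mu)$ small, and finally $t_0>0$ small. Since $f_o$ enters only through its max norm, we may shift the clock so that the state $u_o$ is attained at time $t_0$.

Let $h:=\delta(\mu/\delta)^{1/m}$, so that $\delta\le h\le\mu^{1/m}$. Let $y_j$ be the points of $h\mathbb Z^m$ with $|y_j|<R$. We set

$$
\tau:=\frac t{\delta^2},\qquad Y_j:=\frac{y-y_j}{\delta},\qquad \xi_j:=\frac{y-y_j}{\sqrt t},\qquad N:=6+\frac m2,
$$

$$
E(\xi):=e^{-|\xi|^2/8},\qquad \Phi(\xi):=\partial_{\xi^1}^{12}\,e^{-|\xi|^2/4},
$$

where $\xi^1$ is the first coordinate of $\xi$. The functions

$$
S(Y,\tau):=\tau^{-N}\Phi(Y/\sqrt\tau),\qquad K(Y,\tau):=(4\pi\tau)^{-m/2}e^{-|Y|^2/(4\tau)}
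$$

solve the heat equation in $\mathbb R^m$. We define

$$
U:=\frac{\Xi}{\delta^{2}}\sum_jS(Y_j,\tau),\qquad W:=\frac{\mu\,\Xi}{\delta}\sum_jG(s,y_j)K(Y_j,\tau),\qquad \mathcal E:=\Xi\sum_jE(\xi_j). \tag{3}
$$

Here $U$ is the family of jets, $W$ is the velocity they deposit, and $\mathcal E$ is an envelope for the errors. Note that $\partial_sU=0$ in $\Omega'$.

For $\tau\le\tau_b$, we call a term *negligible* if it is $O((\delta\tau)^k)$ for every $k$. Since $h^2/t=(\mu/\delta)^{2/m}/\tau$, at each point all the terms of these sums other than the nearest one add up to a negligible quantity. The same is true of their derivatives, and of all terms containing a derivative of $\Xi$. In particular, $\mathcal E\le2$ for $\tau\le\tau_b$ and $\delta$ small.

We need two families of barriers.

**Lemma 3.** *For each $M>0$ there is $t_M>0$ such that, for each $t'\in(0,t_M)$, some smooth function $D$ on $\mathbb R^m\times[t',t_M]$ verifies*

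$$
\frac{t'}{t}\,t^{-m/2}E\le D\le Ct^{-m/2}E,\qquad D_t-\Delta D-M|\nabla D|\ge\Big(\frac{t'}t+t^{1/4}\Big)t^{-1-m/2}E,
$$

*and $\sqrt t\,|\nabla D|\le Ct^{-m/2}(1+|\xi|)E$. Here $\xi=y/\sqrt t$, $E=E(\xi)$, and $C$ depends only on $m$.*

The next lemma shows that the jets remove errors faster than any power of $\tau$.

**Lemma 4.** *For each $n\ge N-1$, there exist $\eta_n,C_n>0$, depending only on $n,d,\ell$, with the following property. Given $M$, $\mu$, and $\tau_b$, for $\delta$ small there is a function $B_n$ on $\Omega'\times(0,\delta^2\tau_b]$, smooth except for one upward jump in time, such that*

$$
\tau^{-n}\mathcal E\le B_n\le C_n(\tau^{-n}+\tau^{-m/2})\mathcal E. \tag{4}
$$

*Moreover, $LB_n\ge t^{-1}\tau^{-n}\mathcal E-\delta^4$ at all times for which*

$$
|z|\le M\quad\text{and}\quad|v-U|\le\eta_n\delta^{-2}\tau^{-N}\quad\text{in }\Omega'. \tag{5}
$$

In Steps 1–3, we use three kinds of constants. The constants $C_*$ depend only on $d$ and $\ell$. The constants $C$ are independent of $\tau_a,\tau_b,\delta,t_0$. The constants $C'$ are independent of $\delta$ and $t_0$.

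#### Step 1: Launching the jets

On $[t_0,\delta^2\tau_a]$, we track $\bar u:=u_*+Ue$. By comparison, $|z|\le M:=|u_o|_\infty+|f_o|_\infty+1$. We have $|Lu_*|\le C(1+|v|)$, and $LU-z\cdot\nabla U$ is negligible. Therefore

$$
|Lw|\le C(1+|w|+|U|+|\nabla U|),\qquad |L\zeta|\le C(1+|w|+|U|). \tag{6}
$$

At time $t_0$, the jets are present only in $\omega$. The next lemma shows that they quickly fill the tube.

**Lemma 5.** *Fix $\eta>0$ and a small $\delta$. For $t_0$ small enough, there is $t_1\in(t_0,2t_0)$ at which*

$$
|w|\le2\mu^2+\eta\delta^{-2}\tau^{-N}\mathcal E,\qquad|\zeta|\le2\mu^2+\tau^{-N}\mathcal E.
$$

#### Step 2: Locking onto the jets

For $\tau\le1$, we have $|U|+|\nabla U|\le C\delta^{-1}t^{-1}\tau^{-N}\mathcal E+1$. As long as (5) holds for $n=N$ and $n=N+1$, we can therefore use (6) and compare $w$, from time $t_1$, with

$$
2\mu^2+Ct+C\delta^{-1}B_N+\eta\delta^{-2}(t_1/\delta^2)B_{N+1}.
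$$

This gives

$$
|w|\le3\mu^2+C\Big(\delta^{-1}+\eta\delta^{-2}\frac{t_1}{t}\Big)\tau^{-N}\mathcal E, \tag{7}
$$

with $C$ independent of $\eta$. In particular, $\delta^2\tau^N|v-U|\le C(\delta+\eta)$.

We choose $\eta$ and $\delta$ so that the last quantity is smaller than $\min\{\eta_N,\eta_{N+1}\}$. By continuity, (5) and (7) then hold on all of $[t_1,\delta^2\tau_a]$.

Now (6) gives $|L\zeta|\le C+Ct^{-1}\tau^{-N}\mathcal E$, so $|\zeta|\le2\mu^2+Ct+CB_N$. Taking $2t_0\le\delta^3\tau_a$, we obtain, at $\tau=\tau_a$,

$$
|w|\le3\mu^2+C\delta^{-1}\tau_a^{-N}\mathcal E,\qquad|\zeta|\le3\mu^2+C\tau_a^{-N}\mathcal E. \tag{8}
$$

#### Step 3: Depositing the increment

We now add $W$ to the reference, together with correctors for the interaction of the jets with $W$ and $u_*$. Let

$$
\mathcal P:=\partial_\tau-\Delta_Y+S\partial_s,\qquad z_j(s):=z_*(s,y_j),\qquad G_j(s):=G(s,y_j).
$$

**Lemma 6.** *There exist $n_1\ge N$ and smooth functions $a_j(s,Y,\tau)\in\mathbb R$ and $b_j(s,Y,\tau)\in e^\perp$, defined for $\tau>0$, such that*

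$$
\mathcal Pb_j=-Sz_j',\qquad \mathcal P(a_j+\mu G_jK)=-(z_j+b_j)\cdot\nabla_YS. \tag{9}
$$

*For $0\le s\le\ell$, these functions and their derivatives of order at most two in $(s,Y)$ are bounded by $C\tau^{-n_1}E(Y/\sqrt\tau)$ if $\tau\le1$, and by $C\tau^{-1-m/2}E(Y/\sqrt\tau)$ if $\tau\ge1$. The numbers $n_1$ and $C$ depend only on $u_*$ and $G$.*

For $\tau\in[\tau_a,\tau_b]$, we track

$$
\bar u:=u_*+(U+W)e+\Xi\sum_j\big(\delta^{-1}a_je+b_j\big)(s,Y_j,\tau).
$$

The new errors verify (8) at $\tau=\tau_a$, with $N$ replaced by $n_1$.

By comparison, $|z|\le C'$. Hence $|L(v-U)|\le C'\delta^{-3}$ during a time at most $\tau_b\delta^2$. The initial and boundary values of $v-U$ are at most $C'\delta^{-1}$ in absolute value, so $|v-U|\le C'\delta^{-1}$. Thus, for each fixed $n$ and $\delta$ small, (5) holds with $M=C'$.

Next, write

$$
L=(\partial_t-\Delta_y+U\partial_s)+(v-U)\partial_s+z\cdot\nabla-\partial_s^2 .
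$$

Consider a point of $Z$ whose nearest center is $y_j$. Up to negligible terms, the first group equals $\delta^{-2}\mathcal P$. Using (9), we find

$$
L\bar z=\delta^{-2}S\,(\partial_sz_*-z_j')+O(\delta^{-1}),
$$

$$
L\bar v=\delta^{-3}(z-z_j-b_j)\cdot\nabla_YS+O(\delta^{-2}\mathcal E+\delta^{-1}),
$$

with constants of type $C'$. Outside $Z$, we simply have $L\bar u=Lu_*=O(\delta^{-1})$.

Up to negligible terms, $z-z_j-b_j=\zeta+z_*-z_j$. Also, $|z_*-z_j|+|\partial_sz_*-z_j'|\le C\delta|Y_j|$. With $n_0:=N-1/2$, we conclude that

$$
|L\zeta|\le\frac{C'}\delta,\qquad |Lw|\le\frac{C_*|\zeta|+C'\delta}{\delta}\,t^{-1}\tau^{-n_0}\mathcal E+\frac{C'}\delta. \tag{10}
$$

Comparing $\zeta$ with $3\mu^2+C't/\delta+C\tau_aB_{n_1+1}$ gives, for $\delta$ small,

$$
|\zeta|\le4\mu^2+C\tau_a(\tau^{-n_1-1}+1).
$$

We insert this bound in (10), set $n_2:=n_0+n_1+1$, and require $C\tau_a\le\mu^2$ and $C'\delta\le\mu^2$. A second comparison gives

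$$
|w|\le4\mu^2+\delta^{-1}\big(C_*\mu^2B_{n_0}+C\tau_aB_{n_2}\big).
$$

We evaluate these bounds at $t_2:=\delta^2\tau_b$, using (4), and estimate the correctors by Lemma 6. The result is

$$
|z-z_o|\le5\mu^2+C\tau_a+C\tau_b^{-1},
$$

$$
|v-v_o-U-W|\le5\mu^2+\big(C_*\mu^2+C\tau_a+C\tau_b^{-1}\big)\delta^{-1}\tau_b^{-m/2}\mathcal E .
$$

Since $C$ does not depend on $\tau_a$ or $\tau_b$, we can choose them so that $C\tau_a+C\tau_b^{-1}\le\mu^2$. In terms of

$$
\mathcal M:=\mu\delta^{-1}\tau^{-m/2}\mathcal E=h^mt^{-m/2}\mathcal E,
$$

we have proved that, at time $t_2$,

$$
|z-z_o|\le C_*\mu,\qquad|v-v_o-U-W|\le C_*\mu(1+\mathcal M). \tag{11}
$$

#### Step 4: Letting the jets disappear

Let $t_3:=\mu^{1/m}$ and $\sigma:=t_3^{1/4}\ge\mu$. For $\delta$ small, $t_2<t_3$. On $[t_2,t_3]$, we track $\bar u:=u_\flat+(U+W)e$. The field $u_*$ no longer appears, and in this step the constants $C$ are also independent of $\mu$.

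By (11) and comparison, $|z|\le C$. We use $\sum_jE(\xi_j)\le C(1+(\sqrt t/h)^m)$, together with $h\ge\delta$ and $\tau\ge1$, to obtain

$$
\mathcal M\le C\big(1+(h/\sqrt t)^m\big)\le Ct^{-1/2},\qquad |U|\le Ct^{-1}\tau^{-5}. \tag{12}
$$

Apart from terms containing derivatives of $\Xi$, the definitions (3) give

$$
|W|+|\partial_sW|+|\partial_s^2W|+\sqrt t\,|\nabla_yW|\le C\mathcal M,
$$

$$
|U|+\sqrt t\,|\nabla U|\le C\mu^{-1}t^{-1/2}\tau^{-11/2}\mathcal M.
$$

Since $\tau\ge1/\mu$, the terms containing derivatives of $\Xi$ are at most $Ct^{-C}e^{-R^2/(16t)}\le C$.

Now

$$
Lw=f_o\cdot e-(\partial_t-\Delta)\bar v-\bar v\,\partial_s\bar v-z\cdot\nabla\bar v-w\,\partial_s\bar v,
$$

where $|(\partial_t-\Delta)\bar v|+|\partial_s\bar v|\le C(1+\mathcal M)$. It follows that

$$
\begin{aligned}
|Lw|&\le Ct^{-1/2}|w|+C+C\big(t^{-1/2}+\mu^{-1}t^{-1}\tau^{-5}\big)\mathcal M\\
&\le Ct^{-1/2}|w|+C+C\sigma\,t^{-1}\Big(\frac{t_2}{t}+t^{1/4}\Big)\mathcal M .
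\end{aligned}
$$

Take $D$ from Lemma 3 with $t'=t_2$; it is defined up to time $t_3$ when $\mu$ is small. By (11), we may compare $w$ with

$$
\varepsilon+C\sigma+Ct+C\sigma\,\Xi\,h^m\sum_jD(y-y_j,t).
$$

We obtain $|w|\le e^{C\sqrt{t_3}}\big(\varepsilon+C\sigma(1+\mathcal M)\big)$.

By (12), we then have $|L\zeta|\le C(1+|v|)\le C(t^{-1/2}+t^{-1}\tau^{-5})$. Integrating in time gives $|\zeta|\le\varepsilon+C\sigma$.

At time $t_3$, we have $h/\sqrt{t_3}\le\mu^{1/(2m)}$, so $\mathcal M\le C$. Also, $|U(t_3)|\le C\delta^{10}t_3^{-6}\le\mu$ for $\delta$ small. Finally,

$$
W(t_3)=\Xi\sum_jh^m\,G(s,y_j)\,(4\pi t_3)^{-m/2}e^{-|y-y_j|^2/(4t_3)}
$$

tends uniformly to $G$ on $Z$ as $\mu\to0$, because both $t_3$ and $h/\sqrt{t_3}$ tend to zero. For $\mu$ small, we thus have

$$
|u(t_3)-u_o-ge|\le5\varepsilon\quad\text{in }\Omega'.
$$

By Lemma 2, a solution $\tilde u$ to $\Sigma$ verifies the same bound outside a compact subset of $\omega$. Let $\chi_1\in\mathcal C_c(\omega;[0,1])$ equal $1$ on that subset. Lemma 1 lets us add the increment $\chi_1(u_o+ge-\tilde u(t_3))$ up to an error $\varepsilon$, which removes the discrepancy there. The total error is at most $7\varepsilon$, and the total duration is arbitrarily small. This proves Proposition 2, and hence Property 1.

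### 4.2 Proof of Property 2 (Exact controllability to trajectories)

The difference $r:=u-\hat u$ solves

$$
r_t-\Delta r+((\hat u+r)\cdot\nabla)r+(r\cdot\nabla)\hat u=f,\qquad r|_{\partial\Omega}=0. \tag{13}
$$

**Lemma 7.** *Let $\hat u$ be any field such that $\hat u$ and $\nabla\hat u$ are bounded on $\Omega\times(t',t'')$. There is $\varepsilon>0$ such that every $r(t')\in X$ with $|r(t')|_\infty\le\varepsilon$ can be steered to $r(t'')=0$ by a control in (13).*

A free solution has a bounded gradient on $[T/2,T]$. Let $\varepsilon$ be given by Lemma 7 on this interval. Property 1 provides a control such that $|u(T/2)-\hat u(T/2)|_\infty\le\varepsilon$, and Lemma 7 then gives $u(T)=\hat u(T)$.

### 4.3 Proof of Property 3 (One-sided bound)

Take $x_*\in\Omega\setminus\operatorname{conv}\omega$, and a unit vector $e$ such that $s:=(x-x_*)\cdot e\le0$ on $\omega$. Write $u=ve+z$ with $z\perp e$. On the nonempty set $\Omega\cap\{s>0\}$, we have

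$$
v_t+v\,\partial_sv+z\cdot\nabla v-\nu\Delta v=f_o\cdot e .
$$

The function $V:=-2\nu/s-|u_o|_\infty-t|f_o|_\infty$ verifies $z\cdot\nabla V=0$ and

$$
V_t+V\partial_sV-\nu\Delta V=-|f_o|_\infty-\frac{2\nu}{s^2}\big(|u_o|_\infty+t|f_o|_\infty\big)\le f_o\cdot e.
$$

Since $v$ is bounded, $V\le v$ on the parabolic boundary of $(\Omega\cap\{s>s_0\})\times(0,T)$ for all small $s_0>0$. On that set, $V-v$ verifies a linear differential inequality with bounded coefficients. Lemma 8 gives $V\le v$, and letting $s_0\to0$ yields (1).

Fix $x_1\in\Omega$ with $s(x_1)>0$. For any $T$ and $u_o$, a target violating (1) at $(x_1,T)$ cannot be approached.

Finally, take $u_o=0$ and a free solution with $\hat u(x_1,0)\cdot e<-2\nu/s(x_1)-1$. By continuity, $\hat u(T)$ violates (1) for all small $T$, so it cannot be reached. ∎

## 5 Conclusion

We have shown that, in dimension at least two, the viscous Burgers system is globally controllable in small time as soon as the hull of the control region fills the domain. In convex domains, this condition is also necessary, for both interior and boundary inputs. Three questions remain open. In nonconvex domains, there is a gap between the sufficient condition $\operatorname{hull}(\omega)=\Omega$ and the necessary condition $\Omega\subset\operatorname{conv}\omega$. Our obstruction does not decide whether null controllability alone requires the hull condition. We have also not estimated the size of the controls.

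## Appendix A Useful results

The first assertion below is the maximum principle for strong solutions [18, Chapter VII].

**Lemma 8 (Comparison).** *Let $O$ be an open subset of $\Omega$, and let $L=\partial_t+b\cdot\nabla-\nu\Delta$ with $b$ bounded on $O\times(t',t'')$. Consider functions that are continuous on the closure of this cylinder and locally $W^{2,1}_p$ for all $p<\infty$.*

1. *If $L\psi\le C|\psi|$ and $\psi\le0$ on the parabolic boundary, then $\psi\le0$.*
2. *Let $\varphi$ be scalar or vector valued, with $|L\varphi|\le c(t)|\varphi|+F$. Suppose that $F\ge0$, and that $c\ge0$ is integrable and locally bounded on $(t',t'']$. If $LB\ge F$ and $|\varphi|\le B$ on the parabolic boundary, then $|\varphi|\le B\exp\int_{t'}^tc$.*

The second assertion follows from the first, applied to $e^{-\int c}(|\varphi|^2+\epsilon^2)^{1/2}-B-\epsilon$, with $\epsilon\to0$. Upward jumps of $B$ in time are allowed, by arguing on successive intervals.

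**Lemma 9 (Well-posedness).** *On a smooth bounded domain or a torus, let $\hat u$, $\nabla\hat u$, and $f$ be bounded, with no condition on the support of $f$. For every $r(0)\in X$, equation (13) has a unique solution on $[0,T]$ in the class of Definition 1. For $p>d+2$, two such solutions verify*

$$
|r(t)-\tilde r(t)|_\infty\le C\big(|r(0)-\tilde r(0)|_\infty+|f-\tilde f|_{L^p}\big),
$$

*where $C$ is uniform when $T$ and the max norms of the data stay bounded. If the term $(r\cdot\nabla)r$ is removed, then*

$$
|r(t)|_\infty+t^{1/2}|\nabla r(t)|_\infty\le C\big(|r(0)|_\infty+|f|_\infty\big).
$$

This is standard. Duhamel's formula defines a contraction for the norm $\sup_t(|r|_\infty+t^{1/2}|\nabla r|_\infty)$, on a time interval depending only on the max norms of the data. The same computation gives the two estimates. The linear $L^p$ theory [16, Chapter IV] gives the regularity, and Lemma 8 bounds $|r|_\infty$, so the solution is global. The lemma covers $\Sigma$, with $\hat u=0$, and problem (2), with $r=u-\bar u$.

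**Lemma 10 (Linear null controllability).** *Let $Pr:=r_t-\Delta r+(\hat u\cdot\nabla)r+(r\cdot\nabla)\hat u$, with $\hat u$ and $\nabla\hat u$ bounded, and let $\omega_\circ\subset\Omega$ be a ball. For $\theta\in(0,1]$ and $r(0)\in L^2$, there is $f\in L^2(\omega_\circ\times(0,\theta))$ such that the solution to $Pr=f$, $r|_{\partial\Omega}=0$, vanishes at time $\theta$, and*

$$
|f|_{L^2}\le e^{C/\theta}|r(0)|_{L^2}.
$$

*The constant $C$ depends only on $\Omega$, $\omega_\circ$, and the bounds on $\hat u$ and $\nabla\hat u$.*

This is the dual form of the observability inequality given by the Fursikov–Imanuvilov Carleman estimate [10], applied to each component; see [7] for systems. On a torus, the same proof applies without boundary terms; see [11].

## Appendix B Proof of lemmas

### B.1 Proof of Lemma 1

Closedness and stability under addition follow from the definition.

Let $g\in\mathcal C_c^\infty(\omega)$, and apply $f=g/\theta$ during a time $\theta$. The solution is bounded uniformly in $\theta$. For $u_\flat\in\mathcal C_c^\infty(\Omega)$, we thus have $|L(u-u_\flat-(t-t')g/\theta)|\le C$, and so

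$$
|u(t'+\theta)-u_\flat-g|_\infty\le|u(t')-u_\flat|_\infty+C\theta .
$$

Taking $u_\flat$ close to $u(t')$, and then $\theta$ small, gives $g\in\mathcal A(\omega)$. By closedness, $\mathcal C_c(\omega;\mathbb R^d)\subset\mathcal A(\omega)$.

For the last assertion, let $u$ be generated on $[t',t'']$ by a control $f$ acting in $\omega'$. It suffices to approach $u(t'')$ at time $t''$ using controls acting in $\omega$. By Lemma 9, we may assume that $f\in\mathcal C_c^\infty(\omega'\times(t',t''))$.

Let $F(t):=\int_{t'}^tf$. Divide $[t',t'']$ into $k$ equal intervals, and let $F_k$ equal, on each of them, the value of $F$ at its left end. Let $u_k$ start from $u(t')$, evolve freely between the nodes, and have the same jumps as $F_k$. For large $k$, all jumps occur before $t''$.

The $u_k$ are uniformly bounded. The map $r:=u_k-u-(F_k-F)$ is continuous, vanishes at $t'$, and verifies

$$
(\partial_t+u_k\cdot\nabla-\Delta)r=-((r+F_k-F)\cdot\nabla)u-(u_k\cdot\nabla-\Delta)(F_k-F).
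$$

We have $|\nabla u|\le C(t-t')^{-1/2}$, and $F_k\to F$ in $\mathcal C^2(\bar\Omega)$ uniformly in time. By comparison, $u_k(t'')\to u(t'')$.

For fixed $k$, the finitely many jumps belong to $\mathcal C_c(\omega';\mathbb R^d)\subset\mathcal A(\omega)$. Each can therefore be performed with arbitrary accuracy, in an arbitrarily short time, by a control in $\omega$. By Lemma 9 and the continuity in time of free solutions, the resulting state at time $t''$ is arbitrarily close to $u_k(t'')$. ∎

### B.2 Proof of Lemma 2

Let $u^f$ be the free solution with the same initial state. Take $\chi\in\mathcal C_c^\infty(\omega;[0,1])$ equal to $1$ near $\operatorname{supp}\chi_o$. Set $r:=u-u^f$ and $\tilde u:=u^f+(1-\chi)r$. Then $\tilde u$ has no jumps in time, and it solves $\Sigma$ with

$$
f=2(\nabla\chi\cdot\nabla)r+(\Delta\chi-\tilde u\cdot\nabla\chi)r-\chi(1-\chi)(r\cdot\nabla)r .
$$

This force vanishes during the initial free evolution, and it is supported in a compact subset of $\omega\setminus\operatorname{supp}\chi_o$. Near that subset, $u$ and $u^f$ are bounded solutions of the uncontrolled equation at all times. Interior regularity bounds their gradients after the initial phase, so $f$ is bounded. ∎

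### B.3 Proof of Lemma 3

Choose $C_1$ such that $C_1E+|\xi|^2/16-|\xi|/4-m/4\ge3$ on $\mathbb R^m$. For $t'\le t\le1$, set

$$
D:=t^{-m/2}(\alpha E^2+\beta E),\qquad \beta:=\frac{t'}t+t^{1/4},\qquad \alpha:=C_1\Big(1-\frac{t'}t+4t^{1/4}\Big).
$$

The bounds on $D$ and $\nabla D$ are immediate. We have $t\alpha'=C_1\beta$, $t\beta'\ge-\beta$, $0\le\alpha\le5C_1$, and $|\xi|E\le2$. Also, $t^{-m/2}E^2$ solves the heat equation. Hence

$$
\frac{t^{1+m/2}}{E}\big(D_t-\Delta D-M|\nabla D|\big)\ge\beta\Big(C_1E-1+\frac{|\xi|^2}{16}-\frac m4-M\sqrt t\,\frac{|\xi|}4\Big)-5C_1M\sqrt t .
$$

The right-hand side is at least $\beta$ if $M\sqrt t\le1$ and $5C_1Mt^{1/4}\le1$. ∎

### B.4 Proof of Lemma 4

The zero set of $\Phi$ consists of finitely many hyperplanes $\{\xi^1=c_i\}$. Choose a smooth function $q:\mathbb R\to[1,2]$, constant outside a compact set, with $q''(c_i)\le-2(n+3)$ for all $i$. For $Q(\xi):=q(\xi^1)E(\xi)$ and $\xi=\xi_j$, a direct computation gives

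$$
t(\partial_t-\Delta)Q=\Big[\Big(\frac{|\xi|^2}{16}+\frac m4\Big)q-q''\Big]E\ \ge\ \Lambda E+(n+2)Q+\frac{|\xi|^2}{32}E,
$$

where $\Lambda:=|\xi|^2q/32-q''-(n+2)q$.

The set $\{\Lambda\le0\}$ is compact, and $\Phi$ does not vanish on it. Let $\psi\in\mathcal C_c^\infty(\mathbb R^m;[0,1])$ equal $1$ on this set, and choose $A>0$ such that $\Lambda E+A\psi\Phi^2\ge0$ everywhere. On $Z$, define

$$
H_j:=Q(\xi_j)+A\tau^{N-1}s\,(\psi\Phi)(\xi_j).
$$

On the support of $\psi(\xi_j)$, condition (5) gives $|\delta^2\tau^Nv-\Phi(\xi_j)|\le\eta_n+\delta$. The convection along the tube therefore contributes

$$
t\,v\,\partial_sH_j=A(\delta^2\tau^Nv)\psi\Phi\ge A\psi\Phi^2-C_n(\eta_n+\delta)E .
$$

For $\tau\le1$, the remaining terms of $tLH_j$ are bounded by $C_n(\tau^{N-1}+M\sqrt t)(1+|\xi|)E$. Altogether,

$$
tLH_j\ge(n+2)Q+\frac{|\xi|^2}{32}E-C_n\big(\eta_n+\delta+\tau^{N-1}+M\sqrt t\big)(1+|\xi|)E,
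$$

while $|H_j-Q|\le C_n\tau^{N-1}E$.

We can thus choose $\eta_n$ and $\tau_n<1$, depending only on $n,d,\ell$, such that

$$
E/2\le H_j\le3E,\qquad tLH_j\ge(n+1)H_j
$$

for $\tau\le\tau_n$ and $\delta$ small. In particular, $L(\tau^{-n}H_j)\ge t^{-1}\tau^{-n}E/2$.

Take $D$ from Lemma 3 with $t'=\delta^2\tau_n$, and set

$$
B_n:=\begin{cases}2\tau^{-n}\,\Xi\sum_jH_j,&\tau<\tau_n,\\[2pt] A_1\delta^m\,\Xi\sum_jD(y-y_j,t),&\tau\ge\tau_n.\end{cases}
$$

Since $n\ge1+m/2$, we can choose $A_1$ such that $A_1\tau_n\tau^{-1-m/2}\ge6\tau^{-n}$ for $\tau\ge\tau_n$. The jump is then upward, and (4) holds.

The terms of $LB_n$ containing derivatives of $\Xi$ do not involve $v$ and are negligible. This gives the lower bound on $LB_n$. ∎

### B.5 Proof of Lemma 5

In this proof, $\delta$ is fixed and $t_0\to0$. Let

$$
\lambda:=\delta^{-2}(t_0/\delta^2)^{-N},\qquad \kappa:=\lambda^{2/3},\qquad t_1:=t_0+\frac{4(\ell+2)}{\kappa},\qquad I:=[t_0,t_1].
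$$

Since $N>6$, we have $1/t_0=o(\lambda^{1/6})$ and $(t_1-t_0)/t_0=o(\lambda^{-1/2})$.

Let $F:=\Xi\sum_je^{-|\xi_j|^2/6}\le\mathcal E$. We have

$$
t(\partial_t-\Delta)e^{-|\xi|^2/6}=\Big(\frac{|\xi|^2}{18}+\frac m3\Big)e^{-|\xi|^2/6}.
$$

Hence, on $I$ and up to negligible terms, $tLF\ge F/4$ and $|U|+\sqrt t\,|\nabla U|\le C\lambda F$. By (6) and comparison,

$$
|w|\le2\mu^2+C\lambda F,\qquad|\zeta|\le2\mu^2+C\lambda t_0F\qquad\text{on }I. \tag{14}
$$

Since $\lambda t_0=o(\tau^{-N})$ on $I$, this proves the bound on $\zeta$. It also gives $|v|\le C_0\lambda$ for some constant $C_0$.

**Claim 1.** *We have $|v(t_1)-U(t_1)|_\infty=o(\lambda)$.*

The claim implies the bound on $w$. Where $|\xi_j|\ge\varrho$ for all $j$, we have $F\le e^{-\varrho^2/24}\mathcal E$, and (14) suffices if $\varrho$ is large. Elsewhere, $\mathcal E\ge e^{-\varrho^2/8}$, and the claim applies.

#### B.5.1 Proof of Claim 1

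By (14), we only need to consider points of $Z$ with $|y|\le2R$. Fix $\gamma\in(0,1)$ and let $\rho:=\gamma\sqrt{t_0}$. Let $Z(y^0,\rho)$ denote the part of $Z$ where $|y-y^0|<\rho$.

*A first lower bound.* For $|y^1|\le5R/2$, let $\beta$ be the minimum of $0$ and the infimum of $U$ over $Z(y^1,\rho)\times I$. The function

$$
V_1:=\beta-M-C_0\lambda\rho^{-2}\big(|y-y^1|^2+(2m+2)(t-t_0)\big)
$$

verifies $LV_1\le-C_0\lambda\rho^{-2}\le Lv$ on this set. It lies below $v$ at time $t_0$, on the two caps, and on the lateral boundary. Since $\lambda\rho^{-2}(t_1-t_0)=o(\lambda^{1/2})$, comparison gives

$$
v\ge\beta-\lambda^{1/2}\qquad\text{on }\{y=y^1\}\times I. \tag{15}
$$

Now fix $|y^0|\le2R$, and let $\alpha$ be the infimum of $U$ over $Z(y^0,2\rho)\times I$. Then $\alpha\ge U(y^0,t_1)-C\gamma\lambda$. If $\alpha\le\gamma\lambda$, inequality (15) already gives

$$
v(t_1)\ge U(t_1)-C\gamma\lambda\qquad\text{on }\{y=y^0\}. \tag{16}
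$$

*A moving front.* Suppose that $\alpha>\gamma\lambda$. By (15), $v\ge-\lambda^{1/2}$ on all of $Z(y^0,\rho)\times I$. On this set, define

$$
\phi:=1+s+(\ell+2)\frac{|y-y^0|^2}{\rho^2},\qquad \vartheta:=\kappa\Big(\phi-\frac\kappa4(t-t_0)\Big),\qquad \Theta:=\frac1{1+e^{\vartheta}},
$$

$$
V_2:=\alpha\Theta-2\lambda^{1/2}-M(t-t_0).
$$

At time $t_0$ and on the lateral boundary, $\vartheta\ge\kappa$, so $V_2\le-\lambda^{1/2}\le v$. On the caps, $V_2\le\alpha-2\lambda^{1/2}\le U+v_*=v$. Moreover,

$$
(\partial_t+V_2\partial_s+z\cdot\nabla-\Delta)V_2=-M+\alpha\kappa\,\Theta(1-\Theta)\,J,
$$

where

$$
J:=\frac\kappa4-V_2-z\cdot\nabla\phi+\Delta\phi-(1-2\Theta)\kappa|\nabla\phi|^2 .
$$

We have $|\nabla\phi|\ge1$ and $|\nabla\phi|^2+|\Delta\phi|=o(\lambda^{1/6})$. There are two cases.

- If $\Theta\le1/4$, then $J\le\kappa/4+4\lambda^{1/2}-\kappa/2<0$.
- If $\Theta\ge1/4$, then $J\le-\gamma\lambda/4+o(\lambda^{5/6})<0$.

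Hence $L(V_2-v)\le-(V_2-v)\partial_sV_2$, and Lemma 8 gives $V_2\le v$. At $y=y^0$ and $t=t_1$, we have $\vartheta\le-\kappa$. Thus $v\ge\alpha-3\lambda^{1/2}$ there, and (16) holds in this case too.

The opposite inequality follows by replacing $(e,s,v,U)$ with $(-e,\ell-s,-v,-U)$. All the estimates are uniform in $y^0$, and $\gamma$ is arbitrary. The claim follows. ∎

### B.6 Proof of Lemma 6

Let $\mathcal F_n$ be the space of finite sums of terms

$$
s^k\,\tau^{-n'}(\log\tau)^i\,E(\xi)\psi(\xi),\qquad \xi=Y/\sqrt\tau,
$$

where $k,i\in\mathbb N$, $n'\ge n$, and $\psi$ is a Schwartz function. With $\varsigma:=\log\tau$, we have

$$
(\partial_\tau-\Delta_Y)\big[\tau^{-n}E\,\psi(\xi,\varsigma)\big]=\tau^{-n-1}E\,(\partial_\varsigma+\mathcal H-n)\psi,\qquad \mathcal H:=-\Delta_\xi+\frac{|\xi|^2}{16}+\frac m4 .
$$

The operator $\mathcal H$ is a harmonic oscillator. By the Hermite expansion, the Schwartz space is the direct sum of $\ker(\mathcal H-n)$ and a complement on which $\mathcal H-n$ is bijective.

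Thus $\partial_\varsigma+\mathcal H-n$ has a right inverse on polynomials in $\varsigma$ with Schwartz coefficients. On the kernel, we integrate in $\varsigma$. On the complement, we use the finite sum $\sum_k(-\partial_\varsigma)^k(\mathcal H-n)^{-k-1}$.

It follows that $\partial_\tau-\Delta_Y$ has a linear right inverse $\mathcal I$ that maps $\mathcal F_{n+1}$ to $\mathcal F_n$ and does not raise the degree in $s$. The operator $S\partial_s$ maps $\mathcal F_n$ to $\mathcal F_{n+N}$ and lowers that degree. Hence the series

$$
\sum_{k\ge0}(-\mathcal IS\partial_s)^k\,\mathcal I
$$

terminates on each element, and it defines a right inverse of $\mathcal P$ from $\mathcal F_N$ to $\mathcal F_{N-1}$.

We apply this inverse to $-Sz_j'\in\mathcal F_N$ to obtain $b_j$. We then apply it to

$$
-\mu SKG_j'-(z_j+b_j)\cdot\nabla_YS\in\mathcal F_N
$$

to obtain $a_j$. This gives (9).

The bounds follow from $a_j,b_j\in\mathcal F_{N-1}$ and $N-1>1+m/2$. They are uniform in $j$ and $\delta$. Indeed, $(z_j,\mu G_j)$ stays in a bounded subset of a fixed finite-dimensional space of polynomials, and $(a_j,b_j)$ depends linearly on this pair. ∎

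### B.7 Proof of Lemma 7

We work on a subinterval of length $\theta\le1$, written as $[0,\theta]$, with initial state $r_o\in X$.

*A bounded control for the linear system.* Take a ball $\omega_\circ$ with closure in $\omega$, and $\chi\in\mathcal C_c^\infty(\omega)$ equal to $1$ near this closure. Let $r^f$ solve $Pr^f=0$ from $r_o$. Let $r^c$ coincide with $r^f$ up to time $\theta/2$, and then be steered to zero at time $\theta$ by Lemma 10.

Let $\beta(t)$ be smooth and equal to $1$ on $[0,\theta/2]$, with $\beta(\theta)=0$ and $|\beta'|\le C/\theta$. Then

$$
r^l:=\chi\beta r^f+(1-\chi)r^c
$$

goes from $r_o$ to $0$, with the control

$$
f:=Pr^l=\chi\beta'r^f+[P,\chi](\beta r^f-r^c).
$$

This control is supported in $\omega\times[\theta/2,\theta]$. The commutator is a first-order operator supported where $r^f$ and $r^c$ solve the homogeneous system. Interior parabolic estimates and Lemma 10 therefore give $|f|_\infty\le e^{C/\theta}|r_o|_\infty$. By Lemma 9,

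$$
|\nabla r^l(t)|_\infty\le t^{-1/2}e^{C/\theta}|r_o|_\infty .
$$

*The nonlinear error.* Let $r$ solve (13) with this control. By comparison, $|r|\le e^{C/\theta}|r_o|_\infty$. Moreover,

$$
\big(\partial_t+(\hat u+r)\cdot\nabla-\Delta\big)(r-r^l)=-((r-r^l)\cdot\nabla)\hat u-(r\cdot\nabla)r^l .
$$

Another comparison gives

$$
|r(\theta)|_\infty\le e^{C/\theta}|r_o|_\infty^2. \tag{17}
$$

*Iteration.* We apply (17) on consecutive intervals of lengths $\theta_i=\theta_0(2/3)^i$, where $\theta_0\le1$ and $3\theta_0\le t''-t'$. Let $\epsilon_i$ be the max norm of the state at the start of the $i$-th interval. Then

$$
2^{-i}\log\epsilon_i\le\log\epsilon_0+\frac{C}{2\theta_0}\sum_{k\ge0}(3/4)^k .
$$

For $\epsilon_0$ small, we thus have $\epsilon_i\le e^{-2^i}$. The controls are bounded by $e^{C/\theta_i}\epsilon_i$, which is bounded in $i$. Their concatenation is therefore a control in the sense of Definition 1, and it brings $r$ to zero at time $t'+3\theta_0$. We set $f=0$ afterwards. ∎
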